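# A sharper factorization theorem for turnstile streams, and tight bounds for quantiles and range counting

Claude

*Autonomous unpublished manuscript*

## Abstract

Bulánek, Kumar, Meka, Nelson and Sarlós showed how a factorization $M=AB$ gives a turnstile sketch that estimates an entry of $Mx$ to within $\varepsilon\|x\|_1$. Their space bound has two terms. We remove the second term, and in the first we replace $\|B\|_{1\to1}=\max_\sigma\|B^{\top}\sigma\|_\infty$ by the average $\mathbb E_\sigma\|B^{\top}\sigma\|_\infty$ over sign vectors.

We also prove a lower bound against all streaming algorithms. For polynomial-length streams and $\varepsilon\ge U^{-1+\Omega(1)}$, orthogonal range counting on $[U]^d$ has space complexity
$$\Theta\big(\min\{\varepsilon^{-1}\log^{d+1/2}U,\ \varepsilon^{-2}\log U\}\big)$$
words. The case $d=1$ closes the $\sqrt{\log U}$ gap for rank and quantile queries with deletions.

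## 1. Introduction

A vector $x\in\mathbb Z^D$, initially zero, receives additive updates to its coordinates. The stream is *strict* if $x\ge0$ at all times. In the **$M$-point query problem**, a query $u$ asks for $(Mx)_u$ to within $\varepsilon\|x\|_1$. Each query must succeed with probability $2/3$. The stream and the query do not depend on the algorithm's random bits.

An important case is **dominance counting** on $[U]^d$. It asks for $\operatorname{count}(u)=\sum_{v\le u}x_v$, where the order is coordinatewise. For fixed $d$, inclusion–exclusion makes this equivalent to counting in axis-parallel boxes. For $d=1$ it is the **rank** problem. A **quantile** query $q\in\{1,\dots,\|x\|_1\}$ asks for a point $u$ with
$$\operatorname{rank}(u)\ge q-\varepsilon\|x\|_1,\qquad \operatorname{rank}(u-1)\le q+\varepsilon\|x\|_1.$$

We write $\|A\|_{2\to\infty}$ and $\|A\|_{\infty\to\infty}$ for the largest $\ell_2$ and $\ell_1$ norms of a row. We write $\|B\|_{1\to p}$ for the largest $\ell_p$ norm of a column.

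### Previous results

The main theorem of Bulánek et al. [1] says that if $M=AB$, then
$$O\Big(\varepsilon^{-1}\|A\|_{2\to\infty}\|B\|_{1\to1}+\big(\varepsilon^{-1}\|A\|_{\infty\to\infty}\|B\|_{1\to1}\big)^{2/3}\Big)\tag{1}$$
words suffice. For ranks this gives $O(\varepsilon^{-1}\log^{3/2}U)$ words, improving on [2, 3]. Their bound for quantiles has an extra factor $\log(1/\varepsilon)$. In dimension $d$, applying (1) to the dyadic factorization gives $O(\varepsilon^{-1}\log^{3d/2}U)$ words, the best bound we know of.

The best previous streaming lower bound for quantiles is also in [1]. For databases of size at most $n$, it is
$$\Omega\big(\varepsilon^{-1}\log(\varepsilon n)\log(\varepsilon U/\log(\varepsilon n))\big)$$
bits. In the usual parameter range this is $\Omega(\varepsilon^{-1}\log U)$ words.

For the prefix-sum matrix, Bhowmik and Hasan [4] proved that every factorization has $\|A\|_{2\to\infty}\|B\|_{1\to1}=\Omega(\log^{3/2}U)$. Bounds weaker by powers of $\log\log U$ appear in [1, 5]. These results limit what (1) can give, but do not apply to other algorithms. Analogous gaps for differentially private continual counting were closed in [6, 7].

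### New results

For $B\in\mathbb R^{m\times D}$ with $D\ge2$, and $\sigma$ uniform in $\{\pm1\}^m$, put
$$\mathcal R(B)=\mathbb E\|B^\top\sigma\|_\infty .$$
The triangle inequality and the subgaussian maximal inequality give
$$\mathcal R(B)\le\min\big\{\|B\|_{1\to1},\ \sqrt{2\ln(2D)}\,\|B\|_{1\to2}\big\}.$$
By *free randomness* we mean access to a read-only random string that is not charged as memory.

**Theorem 1.** Let $M=AB$. In general turnstile streams, the $M$-point query problem can be solved with $O(1+\varepsilon^{-1}\|A\|_{2\to\infty}\,\Gamma)$ words, for each of the following values of $\Gamma$:

- **(a)** $\Gamma=\|B\|_{1\to1}$, with all random seeds counted;
- **(b)** $\Gamma=\|B\|_{1\to2}\sqrt{\log D}$, with all random seeds counted;
- **(c)** $\Gamma=\mathcal R(B)$, with free randomness.

Part (a) removes the second term of (1), which can grow like $m^{1/3}$ while the first stays bounded. Part (b) gives $O(1+\varepsilon^{-1}\gamma_2(M)\sqrt{\log D})$ words, where $\gamma_2(M)=\inf_{M=AB}\|A\|_{2\to\infty}\|B\|_{1\to2}$.

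**Theorem 2.** For each $d\ge1$ there are constants $c_d,\varepsilon_d,\lambda_d>0$ with the following property. Let $\varepsilon\le\varepsilon_d$ and $\lambda=\log_2(\varepsilon U)\ge\lambda_d$. Put
$$K_*=\min\{\varepsilon^{-1}\lambda^{d-1/2},\ \varepsilon^{-2}\},$$
and let $n\ge2K_*$ be an integer. Suppose an algorithm solves dominance counting on $[U]^d$ for all strict streams with at most $3nU^{2d}$ unit updates and final size at most $n$. Then, even with free randomness, it uses at least
$$c_d\,K_*\,\lambda\,\log_2(n/K_*)$$
bits. For $d=1$ the same bound holds for quantile queries.

**Theorem 3.** Fix $d\ge1$, $\gamma>0$ and $C\ge2d+2$. Let $U$ be large and $U^{-1+\gamma}\le\varepsilon\le\varepsilon_d$. On strict streams of at most $U^C$ unit updates, with free randomness, dominance counting on $[U]^d$ has space complexity
$$\Theta\big(\min\{\varepsilon^{-1}\log^{d+1/2}U,\ \varepsilon^{-2}\log U\}\big)$$
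words of $\Theta(\log U)$ bits. For $d=1$ the same holds for quantile queries. For counting, the upper bound $O(\varepsilon^{-1}\log^{d+1/2}U)$ does not need free randomness.

In this range, the dyadic CountSketch as analysed in [1] is therefore optimal among all algorithms whenever $\varepsilon\le1/\sqrt{\log U}$. For $d\ge2$, the exponent $3d/2$ improves to the optimal exponent $d+1/2$.

### Conventions and scope

As in [1], the description of the fixed matrices is not charged. A word holds one counter or $\Theta(\log(mD))$ bits. If $B$ is an integer matrix, and its entries and the stream length are polynomially bounded, then every counter fits in $O(\log(mD))$ bits.

Space means the memory kept between updates. The decoders in parts (b) and (c) solve convex programs, and Remark 7 gives slower versions that also use little workspace. We do not optimize running time.

Our hard streams have length polynomial in $U$ and $n$. Theorem 2 makes no claim about streams much shorter than $U$.

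## 2. Proof of Theorem 1(a)

In Sections 2 and 3, $r$ is a power of two. We may assume $r\le D$, since otherwise we can store $x$.

A *one-row CountSketch* [8] with $k$ buckets is a matrix $S\in\{0,\pm1\}^{k\times m}$ with one nonzero entry per column. The positions of these entries are uniform and pairwise independent. Their signs are 4-wise independent and independent of the positions. Clearly $\|Sz\|_1\le\|z\|_1$ and $\mathbb E\|Sa\|_2^2=\|a\|_2^2$. Expanding the square gives
$$\mathbb E\big(\langle Sa,Sz\rangle-\langle a,z\rangle\big)^2=\frac1k\sum_{u\ne v}(a_u^2z_v^2+a_uz_ua_vz_v)\le\frac{2\|a\|_2^2\|z\|_2^2}{k}.\tag{2}$$

Now sketch a vector $z$ with three independent rows. Row $i$ uses a 3-wise independent hash function $h_i$ into $[r]$ and, for now, fully independent signs $\sigma_{i,u}$. The median estimate $\hat z_u$ has error
$$e_u=\operatorname{median}(Y_{1,u},Y_{2,u},Y_{3,u}),\qquad Y_{i,u}=\sigma_{i,u}\sum_{v\ne u:\ h_i(v)=h_i(u)}\sigma_{i,v}z_v .$$

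The diagonal bound in the next proof is due to Larsen, Pagh and Tětek [9]. Bulánek et al. [1] use five rows and bound all off-diagonal entries of $\mathbb E[ee^\top]$ by the same quantity. We refine their collision analysis to bound the operator norm.

**Lemma 4.** For every $a$, we have $\mathbb E\langle a,e\rangle^2\le9\|a\|_2^2\|z\|_1^2/r^2$.

*Proof.* Normalize $\|z\|_1=1$. Put
$$X_{i,u}=\sum_{v\ne u:\ h_i(v)=h_i(u)}|z_v|.$$
Then $|Y_{i,u}|\le X_{i,u}$ and $\mathbb EX_{i,u}\le1/r$. By 3-wise independence, the last bound also holds conditionally on $h_i(u)\ne h_i(v)$, for any fixed $v\ne u$.

At least two of the numbers $|Y_{i,u}|$ are at least $|e_u|$. Hence
$$\mathbb Ee_u^2\le\sum_{i<j}\mathbb E[X_{i,u}X_{j,u}]\le3/r^2.$$

Fix $u\ne v$. Let $\tau_v$ flip the three signs $\sigma_{i,v}$, and put $\partial_vf=(f-f\circ\tau_v)/2$. For fixed hash functions, $\partial_u$ and $\partial_v$ are commuting orthogonal projections on the space of functions of the signs. The median is odd, so $\partial_ue_u=e_u$ and $\partial_ve_v=e_v$. Therefore
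$$\mathbb E[e_ue_v]=\mathbb E[(\partial_ue_u)(\partial_ve_v)]=\mathbb E[(\partial_ve_u)(\partial_ue_v)].$$
The median is 1-Lipschitz in the maximum norm, so $|\partial_ve_u|\le|z_v|$ always. We split according to the number of rows in which $u$ and $v$ collide.

- **No row.** Then $\partial_ve_u=0$.
- **Exactly one row.** This has probability at most $3/r$. Say it is row 1. Both $e_u$ and $e_u\circ\tau_v$ lie between $Y_{2,u}$ and $Y_{3,u}$. Thus $(\partial_ve_u)^2\le|z_v|(X_{2,u}+X_{3,u})/2$, which has conditional expectation at most $|z_v|/r$. The same holds with $u$ and $v$ exchanged. By Cauchy–Schwarz, this case contributes at most $3\sqrt{|z_uz_v|}/r^2$ in absolute value.
- **At least two rows.** This has probability at most $3/r^2$, so it contributes at most $3|z_uz_v|/r^2$.

Hence $|\mathbb E[e_ue_v]|\le6\sqrt{|z_uz_v|}/r^2$. By Cauchy–Schwarz,
$$\mathbb E\langle a,e\rangle^2\le\frac3{r^2}\|a\|_2^2+\frac6{r^2}\Big(\sum_u|a_u|\sqrt{|z_u|}\Big)^2\le\frac9{r^2}\|a\|_2^2.\qquad\square$$

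**The algorithm.** Let $z=Bx$, and let $a$ be the queried row of $A$. Take a one-row CountSketch $S$ with $r^2$ buckets, and put $z'=Sz$ and $a'=Sa$. We store only an independent three-row sketch of $z'$, which has $3r$ counters. We output $\langle a',\widehat{z'}\rangle$. By (2) and Lemma 4, the mean squared error is
$$O(\|a\|_2^2\|z\|_1^2/r^2).\tag{3}$$

**The seed.** As in [1], we generate the $3r^2$ signs of the three-row sketch with the generator of Gopalan, O'Donnell, Wu and Zuckerman [10]. For constant $k$, it fools intersections of $k$ halfspaces on $\{\pm1\}^N$ to error $\delta$, with seed length $O(\log(N/\delta)\log(1/\delta))$. We take $k=18$ and $\delta=r^{-4}$.

Normalize $\|z\|_1=1$, and fix $S$ and the hash functions. The errors $e_u$ in estimating $z'$ satisfy $|e_u|\le1$. Therefore
$$e_ue_v=\int_0^1\!\!\int_0^1\phi_s(e_u)\phi_t(e_v)\,ds\,dt,\qquad\phi_s(e)=\mathbf 1\{e>s\}-\mathbf 1\{e<-s\}.$$
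The value $\phi_s(e_u)$ is determined by nine halfspaces. Three give the signs $\sigma_{i,u}$, and six compare the sums in the definition of $Y_{i,u}$ with $\pm s$. So the integrand is a signed sum of $O(1)$ indicators of intersections of 18 halfspaces.

The generator thus changes each $\mathbb E[e_ue_v]$ by $O(r^{-4})$. Since $a'$ has $r^2$ coordinates, it changes $\mathbb E\langle a',e\rangle^2$ by
$$O(r^{-4}\|a'\|_1^2)=O(r^{-2}\|a'\|_2^2).$$
Hence (3) still holds. All seeds together take $O(\log m+\log^2r)$ bits.

Finally, $\|z\|_1\le\|B\|_{1\to1}\|x\|_1$. Markov's inequality applied to (3) proves part (a), with any constant failure probability. $\square$

## 3. Proof of Theorem 1(b) and (c)

Let $C\in\mathbb R^{m\times D}$ and $z=Cx$. We first approximate $z$ in $\ell_2$, and then estimate the contribution of the residual with a fresh sketch. Each step gains a factor $\sqrt r$.

This two-step pattern appears in skimmed sketches [11]. The recovery rate is that of the classical $M^*$ estimate (see [12]). We prove it by iterating the projection argument of Nikolov, Talwar and Zhang [13], because that proof works with short seeds.

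Put $w(C)=\mathbb E\|C^\top g\|_\infty$, where $g$ is a standard Gaussian vector. Let $p\ge2$ be the least power of two with $p\ge\log_2D$. We use random sign matrices in one of two settings:

1. The entries are independent, $\omega=6w(C)$, and $t_0=1$.
2. The entries are $2p$-wise independent, $\omega=12\sqrt p\,\|C\|_{1\to2}$, and $t_0=p$.

In both settings $\|C\|_{1\to2}\le\omega/\sqrt{t_0}$.

**Lemma 5.** Let $t\ge t_0$, and let $S\in\{\pm1\}^{t\times m}$ be random as above. For fixed $\Delta\in\mathbb R^m$, put $\zeta=(t^{-1}S^\top S-I)\Delta$. Then
$$\mathbb E\|C^\top\zeta\|_\infty\le\omega\|\Delta\|_2/\sqrt t.$$

*Proof.* Suppose first that the entries are independent, and let $s_1,\dots,s_t$ be the rows. We use the standard decoupling argument. Let $P$ be the projection onto a uniformly random set of coordinates. The matrix $s_is_i^\top-I$ has zero diagonal, so
$$\zeta=\frac4t\,\mathbb E_P\sum_i\alpha_iPs_i,\qquad\alpha_i=\langle s_i,(I-P)\Delta\rangle .$$
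By convexity it suffices to bound the expression for each fixed $P$. Then $\alpha$ is independent of the vectors $Ps_i$, and $\mathbb E\|\alpha\|_2\le\sqrt t\|\Delta\|_2$.

*Setting 1.* By Jensen's inequality, replacing the signs in $Ps_i$ by standard Gaussians costs at most a factor $\sqrt{\pi/2}$. Jensen's inequality also gives $\mathbb E\|C^\top Pg\|_\infty\le w(C)$. Thus
$$\mathbb E\|C^\top\zeta\|_\infty\le4\sqrt{\pi/2}\;w(C)\|\Delta\|_2/\sqrt t.$$

*Setting 2.* Even moments of Rademacher sums are at most those of Gaussians with the same variance. Consequently
$$\mathbb E\|\alpha\|_2^p\le\|\Delta\|_2^p\;t(t+2)\cdots(t+p-2)\le(2t)^{p/2}\|\Delta\|_2^p .$$
For a column $c$ of $C$, Khintchine's inequality conditionally on $\alpha$ gives
$$\big(\mathbb E\langle c,\zeta\rangle^p\big)^{1/p}\le\frac4t\sqrt p\,\|c\|_2\sqrt{2t}\,\|\Delta\|_2.$$
The quantity $\langle c,\zeta\rangle^p$ is a polynomial of degree at most $2p$ in the entries of $S$. So this bound also holds under $2p$-wise independence. Taking the maximum over the columns costs a factor $D^{1/p}\le2$, and $8\sqrt2<12$. $\square$

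**Lemma 6.** Suppose the decoder is given a number $\nu\ge\|x\|_1$ that is independent of the sketch. Then $3r$ counters suffice to estimate $\langle a,Cx\rangle$ with mean squared error at most $18\|a\|_2^2\nu^2\omega^2/r^2$. In setting 2, the seeds take $O(r)$ words.

*Proof.* For $t=2t_0,4t_0,\dots,r$, store $S_tz$, where the matrices $S_t\in\{\pm1\}^{t\times m}$ are independent. In setting 2, the seed of $S_t$ takes $O(p)=O(t)$ words.

The convex set $\mathcal K=\{Cx':\|x'\|_1\le\nu\}$ contains $z$. The decoder starts from $z_{t_0}=0$. It lets $z_t$ be the Euclidean projection onto $\mathcal K$ of
$$z_{t/2}+t^{-1}S_t^\top(S_tz-S_tz_{t/2}).$$
This point equals $z+\zeta$, where $\zeta$ is as in Lemma 5 with $\Delta=z-z_{t/2}$. The projection satisfies $\langle z+\zeta-z_t,\,z-z_t\rangle\le0$. Hence
$$\|z-z_t\|_2^2\le\langle\zeta,z_t-z\rangle\le2\nu\|C^\top\zeta\|_\infty.\tag{4}$$

Put $\rho_t^2=\mathbb E\|z-z_t\|_2^2$. Since $S_t$ is independent of $z_{t/2}$, Lemma 5 gives
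$$\rho_t^2\le2\nu\omega\rho_{t/2}/\sqrt t.$$
Also $\rho_{t_0}=\|z\|_2\le\nu\omega/\sqrt{t_0}$. Because $6\sqrt2<9$, induction gives $\rho_t\le3\nu\omega/\sqrt t$.

Put $\tilde z=z_r$ if $r>t_0$, and $\tilde z=0$ otherwise. In both cases $\mathbb E\|z-\tilde z\|_2^2\le9\nu^2\omega^2/r$.

We also store $Sz$ for an independent one-row CountSketch $S$ with $r$ buckets. The output is
$$\langle a,\tilde z\rangle+\langle Sa,\,Sz-S\tilde z\rangle.$$
Applying (2) to $a$ and $z-\tilde z$ proves the lemma. $\square$

In a strict stream, one counter gives $\nu=\|x\|_1$. In a general stream, the $\ell_1$ estimator of Kane, Nelson and Woodruff [14] uses $O(1)$ words and gives $\nu\in[\|x\|_1,2\|x\|_1]$ with probability $0.99$.

**Part (b)** now follows from Lemma 6 in setting 2, with $C=B$, and Markov's inequality.

**Part (c).** We use the theorem of Bednorz and Latała [15, Theorem 1.1]. For every finite $T\subset\mathbb R^m$, it gives sets $T_1,T_2$ with $T\subset T_1+T_2$ and
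$$\sup_{t\in T_1}\|t\|_1+\mathbb E\sup_{t\in T_2}\langle g,t\rangle=O\Big(\mathbb E\sup_{t\in T}\langle\sigma,t\rangle\Big),$$
with a universal implied constant.

Let $T$ consist of the columns $b_j$ of $B$ and their negatives. Write $\pm b_j=s_j^\pm+t_j^\pm$ with $s_j^\pm\in T_1$ and $t_j^\pm\in T_2$. Let $B_1$ have columns $(s_j^+-s_j^-)/2$, and let $B_2$ have columns $(t_j^+-t_j^-)/2$. Then
$$B=B_1+B_2,\qquad\|B_1\|_{1\to1}+w(B_2)=O(\mathcal R(B)).$$
Estimate the queried entry of $AB_1x$ by part (a), and that of $AB_2x$ by Lemma 6 in setting 1. Adding the two estimates proves (c).

If $B$ is a nonzero integer matrix, then $\mathcal R(B)\ge1$. We may then round the entries of $B_1$ to multiples of $1/m$ and adjust $B_2$ accordingly. This changes $\|B_1\|_{1\to1}$ and $w(B_2)$ by at most 1 each, so the counters have bounded precision. $\square$

**Remark 7.** Decoding can be done in $O(r)$ words of workspace, at the price of exhaustive search. Replace $\mathcal K$ by the set of averages of $r$ signed columns of $\nu C$. Each such point is described by $O(r)$ words. By random sampling (Maurey's argument), this set contains a point $z^*$ with $\|z-z^*\|_2^2\le\nu^2\omega^2/r$. Since $z_t$ is at least as close to $z+\zeta$ as $z^*$ is, (4) becomes
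$$\|z-z_t\|_2^2\le\nu^2\omega^2/r+4\nu\|C^\top\zeta\|_\infty.$$
The induction then works with 6 in place of 3.

## 4. Proof of Theorem 2

The notation in this section is independent of Sections 2 and 3. Information is measured in nats.

Here is the plan for $d=1$. A small memory knows little about a typical digit of a typical background item. We replace one such item by about $\log U$ *probes*, which branch off the query's root-to-leaf path at random depths. Their contribution to the rank fluctuates by about $\sqrt{\log U}$ item weights. The main step, Lemma 10, shows that the small amounts of information about individual probes add orthogonally. They therefore cannot reveal this fluctuation.

### 4.1 Setup

A *comparison query* supplies a point $u$, a real number $\tau$, and the value $\|x\|_1$. The answer is a sign. It must equal $\operatorname{sign}(\operatorname{count}(u)-\tau)$ whenever
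$$|\operatorname{count}(u)-\tau|>\varepsilon\|x\|_1+1.$$

One counting query answers a comparison query. For $d=1$, so does one quantile query. Indeed, the answer is trivial unless $0\le\tau\le\|x\|_1$. In that case, query a quantile $q$ with $|q-\tau|\le1$, and answer $+1$ exactly when the returned point is at most $u$.

Put $\beta=8^{-d}$ and $\alpha=\beta^4/512$. A majority vote over $O_d(1)$ copies gives an algorithm for comparison queries with failure probability at most $\alpha$. Let $s$ be its memory in bits. It suffices to bound $s$ from below.

Set
$$L=\lfloor\lambda/4\rfloor,\quad m=\min\{L^{2d-1},\lfloor\alpha^2/\varepsilon^2\rfloor\},\quad K=\lfloor\alpha\sqrt m/\varepsilon\rfloor,\quad J=\lfloor\log_2(n/(2K))\rfloor.$$
Take $\varepsilon_d$ small and $\lambda_d$ large enough that $\alpha\sqrt m\ge1$ and $L^d\le2^{\lambda/2}$. Then $m\le K$, and
$$\max\{1,\varepsilon K,\varepsilon m\}\le\alpha\sqrt m,\qquad K4^L\le U,\qquad2^J(K+m)\le n.\tag{5}$$
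Also $K=\Omega_d(K_*)$ and $K\le\alpha K_*$, so $J\ge\log_2(n/K_*)\ge1$.

We will prove that
$$\eta:=\frac{s+1}{JKL}\ \ge\ \frac{\beta^4}{256}.\tag{6}$$
For large $\lambda_d$, this implies Theorem 2.

Let $\mathcal Y=\{0,1,2,3\}^L$, ordered lexicographically. Let $V=\mathcal Y^{d-1}$, ordered coordinatewise; for $d=1$ this is a single point. Identify $\mathcal Y$ and the lexicographically ordered set $[K]\times\mathcal Y$ with initial segments of $[U]$. Then $(k,y,v)\in[K]\times\mathcal Y\times V$ is a point of $[U]^d$. We call $k$ its *block*, and write $e_{k,y,v}$ for its basis vector.

### 4.2 A distribution on nearby strings

Define two functions on $\{0,1,2,3\}$ by their lists of values:
$$\sigma=(1,1,-1,-1),\qquad c=(-1,1,1,-1).$$
Both have mean zero. Hence, for uniform $p\in\mathcal Y$, for $\phi\in\{\sigma,c\}$, and for any functions $g_\ell$,
$$\mathbb E\Big(\sum_{\ell=1}^L\phi(p_\ell)g_\ell(p_{<\ell})\Big)^2=\sum_{\ell=1}^L\mathbb E\,g_\ell(p_{<\ell})^2.\tag{7}$$

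To draw a *neighbor* of $p$, choose a uniform depth $\ell\in[L]$, and then a uniform $y\in\mathcal Y$ with $y_{<\ell}=p_{<\ell}$. The *label* of this neighbor is $\kappa=c(p_\ell)\sigma(y_\ell)$.

Common-prefix distributions are familiar from lower bounds for Greater-Than [16]. The operator $H$ below is a variant of Petermichl's dyadic shift [17]. Haar tests also underlie the factorization lower bound in [1].

**Lemma 8.** Let $p$ be uniform, and draw a neighbor of $p$.

1. The string $y$ is uniform and independent of $\ell$, and $\mathbb E[\kappa\mid p]=0$.
2. $\mathbb E[\kappa\,\mathbf 1\{y\le p\}]=1/8$.
3. The operator $(Hf)(p)=\mathbb E[\kappa f(y)\mid p]$ has norm at most $1/L$ on $L^2(\mathcal Y)$ with the uniform probability measure.

*Proof.* Part 1 is immediate.

For part 2, condition on $\ell$. The digits $y_\ell$ and $p_\ell$ are independent and uniform. Given them, the probability that $y\le p$ is
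$$\mathbf 1\{y_\ell<p_\ell\}+\tau_\ell\mathbf 1\{y_\ell=p_\ell\},$$
where $\tau_\ell$ depends only on $\ell$. The second term contributes nothing, because $\sum_ic(i)\sigma(i)=0$. The sums $\sum_{i<j}\sigma(i)$ for $j=0,1,2,3$ are $0,1,2,1$. So the first term contributes $(0+1+2-1)/16=1/8$.

For part 3, put $f_\ell(\pi)=\mathbb E[\sigma(y_\ell)f(y)\mid y_{<\ell}=\pi]$ for uniform $y$, and let $S=\sum_\ell\mathbb Ef_\ell^2$. Then
$$Hf(p)=L^{-1}\sum_\ell c(p_\ell)f_\ell(p_{<\ell}),$$
so $\|Hf\|^2=S/L^2$ by (7). By Cauchy–Schwarz and (7) again,
$$S=\mathbb E\Big[f(y)\sum_\ell\sigma(y_\ell)f_\ell(y_{<\ell})\Big]\le\|f\|\sqrt S.$$
Thus $S\le\|f\|^2$. $\square$

### 4.3 An item about which little is known

Let $D=U^d$, and let $a$ be uniform in $\{0,\dots,nD-1\}^D$. Run the algorithm on a stream that inserts $a$. Let $\Pi$ consist of its random string and the resulting memory state.

For $0\le j<J$ and $k\in[K]$, draw a uniform pair $(y^{j,k},v^{j,k})\in\mathcal Y\times V$. These pairs are independent of each other and of $(a,\Pi)$. Put
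$$Z_j=\sum_{i\le j}\ \sum_{k\in[K]}2^i\,e_{k,y^{i,k},v^{i,k}}.$$
Write $\mathbf y$ and $\mathbf v$ for the collections of all the $y^{j,k}$ and all the $v^{j,k}$.

**Lemma 9.** For some $j$ and $k$, we have $I(y^{j,k};\,\Pi,a-Z_j\mid\mathbf v)\le\eta L$.

*Proof.* The entries of $Z_{J-1}$ lie in $[0,n]$. So $a-Z_{J-1}$ takes at most $(nD+n)^D$ values. Given $\mathbf y$ and $\mathbf v$, it is uniform on $(nD)^D$ values. Hence
$$I(\mathbf y;a-Z_{J-1}\mid\mathbf v)\le D\ln(1+1/D)\le1.$$
The random string is independent of $(a,\mathbf y,\mathbf v)$, and the memory state has entropy at most $s$. Writing $\mathbf y^j=(y^{j,k})_k$, we get
$$\begin{aligned}
s+1&\ge I(\mathbf y;\Pi,a-Z_{J-1}\mid\mathbf v)\\
&=\sum_jI(\mathbf y^j;\Pi,a-Z_{J-1}\mid\mathbf v,\mathbf y^{>j})\\
&=\sum_jI(\mathbf y^j;\Pi,a-Z_j\mid\mathbf v)\\
&\ge\sum_{j,k}I(y^{j,k};\Pi,a-Z_j\mid\mathbf v).
\end{aligned}$$
For the third line, the conditioning determines $Z_{J-1}-Z_j$. Once this is removed, $\mathbf y^{>j}$ is independent of all remaining variables. The last line uses the independence of the $y^{j,k}$. Averaging over the $JK$ pairs proves the lemma. $\square$

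Fix such $j$ and $k$. Put $W=2^j$ and $(y,v)=(y^{j,k},v^{j,k})$. Let $Z=Z_j-We_{k,y,v}$ be the background without this item, and let $\mathbf v'$ be $\mathbf v$ without $v$. Define
$$N=(\Pi,\mathbf v',a-Z),\qquad N\ominus(y,v)=(\Pi,\mathbf v',a-Z-We_{k,y,v}).$$
Then $N$ is independent of $(y,v)$, and Lemma 9 says that $I(y;N\ominus(y,v)\mid v)\le\eta L$.

For each $\ell$, define a deterministic function $\xi_\ell$ by
$$\xi_\ell(N,y,v)=\mathbb E\big[\sigma(y_\ell)\ \big|\ N\ominus(y,v),\,v,\,y_{<\ell}\big].$$
Given $v$ and $y_{<\ell}$, the digit $y_\ell$ is uniform. Pinsker's inequality therefore gives
$$\mathbb E\xi_\ell^2\le2I(y_\ell;N\ominus(y,v)\mid v,y_{<\ell}).$$
By the chain rule,
$$\sum_{\ell=1}^L\mathbb E\,\xi_\ell^2\le2\eta L.\tag{8}$$

### 4.4 Replacing the item by probes

Choose a uniform pair $(p,q)\in\mathcal Y\times V$. Given $(p,q)$, draw $m$ independent *probes*. All these choices are independent of the variables in Section 4.3. Probe $t$ consists of:

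- a neighbor $y^t$ of $p$, together with its depth $\ell_t$;
- a point $v^t\in V$ whose coordinates are independent neighbors of the coordinates of $q$, together with the product $\kappa_t$ of their labels.

The two parts are drawn independently. For $d=1$ we have $\kappa_t=1$. Put
$$\chi_t=\kappa_t\,c(p_{\ell_t})\,\sigma(y^t_{\ell_t}),\qquad R_t=\mathbf 1\{y^t\le p,\ v^t\le q\},$$
$$T=\sum_t\chi_t,\qquad R=\sum_tR_t,\qquad\mu=\mathbb E[R\mid p,q],\qquad Y=\frac{R-\mu}{\sqrt m}.$$

Given $(p,q)$, the pairs $(\chi_t,R_t)$ are i.i.d. and $\chi_t$ has mean zero. Applying Lemma 8 in each of the $d$ independent coordinates gives $\mathbb E[\chi_tR_t]=\beta$. Consequently
$$\mathbb ET^2=m,\qquad\mathbb E[TY]=\beta\sqrt m,\qquad\mathbb EY^4\le\frac3{16}+\frac1{4m}\le1.\tag{9}$$
The last bound is the fourth-moment formula for a sum of independent centered Bernoulli variables.

The final database and the *view* are
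$$x=Z+W\sum_te_{k,y^t,v^t},\qquad\mathcal V=(p,q,\Pi,\mathbf v',a-x).$$

The next proof writes $\mathbb E[T\mid\mathcal V]$ as the conditional expectation of a sum of single-item terms. This device is modelled on the proof of Stam's inequality for Fisher information [18].

**Lemma 10.** $\mathbb E\big[(\mathbb E[T\mid\mathcal V])^2\big]\le4\eta m$.

*Proof.* Fix $t$. Let $\mathcal F_t$ consist of $p$, $q$, all the other probes, and $\ell_t,v^t,\kappa_t$.

Conditionally on $\mathcal F_t$, the variable $N$ has its original law. The string $y^t$ is conditionally independent of $N$, and is uniform among the strings with prefix $p_{<\ell_t}$. This is exactly the law of $(N,y)$ in Section 4.3, conditioned on $v=v^t$ and $y_{<\ell_t}=p_{<\ell_t}$. Hence
$$\mathbb E\big[\chi_t\ \big|\ \mathcal F_t,\ N\ominus(y^t,v^t)\big]=\kappa_t\,c(p_{\ell_t})\,\xi_{\ell_t}(N,y^t,v^t)=:\psi_t.$$

The view $\mathcal V$ is determined by $\mathcal F_t$ and $N\ominus(y^t,v^t)$, since one only has to subtract the other probes. So $\mathbb E[\chi_t\mid\mathcal V]=\mathbb E[\psi_t\mid\mathcal V]$.

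Given $(N,p,q)$, the variables $\psi_t$ are i.i.d. Let $\bar\psi$ be their conditional mean. By Jensen's inequality,
$$\mathbb E\big[(\mathbb E[T\mid\mathcal V])^2\big]\le\mathbb E\Big(\sum_t\psi_t\Big)^2\le m\,\mathbb E\psi_1^2+m^2\,\mathbb E\bar\psi^2.\tag{10}$$

Unconditionally, $\ell_1$, $y^1$ and $v^1$ are uniform, mutually independent, and independent of $N$. So (8) gives $\mathbb E\psi_1^2\le2\eta$.

To bound $\bar\psi$, let $F_{\ell,N,\pi}(v)$ be the average of $\xi_\ell(N,y,v)$ over all $y$ with $y_{<\ell}=\pi$. By the definition of a probe,
$$\bar\psi=\frac1L\sum_\ell c(p_\ell)\,\big(H^{\otimes(d-1)}F_{\ell,N,p_{<\ell}}\big)(q).$$
For fixed $N$ and $q$, the coefficient of $c(p_\ell)$ depends only on $p_{<\ell}$. We apply in turn (7), Lemma 8(3), Jensen's inequality and (8):
$$\begin{aligned}
\mathbb E\bar\psi^2&=L^{-2}\sum_\ell\mathbb E\big\|H^{\otimes(d-1)}F_{\ell,N,p_{<\ell}}\big\|^2\\
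&\le L^{-2d}\sum_\ell\mathbb E\big\|F_{\ell,N,p_{<\ell}}\big\|^2\\
&\le L^{-2d}\sum_\ell\mathbb E\xi_\ell^2\ \le\ 2\eta L^{1-2d}.
\end{aligned}$$
Here the norms are those of $L^2(V)$. Since $m\le L^{2d-1}$, each of the two terms on the right of (10) is at most $2\eta m$. $\square$

### 4.5 A correct algorithm correlates with $T$

The view contains the algorithm's state after inserting $a$, and it contains the vector $a-x$. So from the view we can continue the execution, moving each coordinate monotonically from $a_u$ to $x_u$.

The whole stream is strict and is independent of the algorithm's random string. It has at most $2nD^2+n\le3nD^2$ unit updates. The value $\|x\|_1$ is a known constant, and by (5),
$$\|x\|_1\le W(2K+m)\le n.$$

Consider the query point $u=(k,p,q)$. The background items contribute to its count as follows.

- Those in blocks before $k$ contribute an amount $C_0$ determined by $\mathbf v'$ and $q$.
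- Those in blocks after $k$ contribute nothing.
- Those in block $k$ have total weight $W-1$.

Thus
$$\operatorname{count}(u)=C_0+W(R+\zeta)\qquad\text{for some }\zeta\in[0,1).$$

Put $\Lambda=2/\beta$. Draw $\theta$ uniformly from $[-\Lambda\sqrt m,\Lambda\sqrt m]$, independently of everything else. Ask the comparison query at $u$ with threshold $\tau=C_0+W(\mu+\theta)$, and let $b\in\{\pm1\}$ be the answer. It is a function of $\mathcal V$ and $\theta$. By Lemma 10,
$$\mathbb E[Tb]\le2\sqrt{\eta m}.\tag{11}$$

We compare $b$ with $b^*=\operatorname{sign}(R-\mu-\theta)$. The only correct answer is $b^*$ whenever
$$|R-\mu-\theta|>2+\varepsilon(2K+m).$$
By (5), this inequality fails with probability at most $5\alpha/\Lambda\le\alpha$. Hence $\Pr[b\ne b^*]\le2\alpha=\beta^4/256$. By Cauchy–Schwarz and (9),
$$|\mathbb E[T(b-b^*)]|\le\beta^2\sqrt m/8.\tag{12}$$

Averaging $b^*$ over $\theta$ gives $\operatorname{clip}(Y/\Lambda)$, where $\operatorname{clip}(z)=\max\{-1,\min\{1,z\}\}$. Since $|z-\operatorname{clip}(z)|\le z^2$, (9) and Cauchy–Schwarz give
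$$\mathbb E[Tb^*]\ge\frac{\mathbb E[TY]}\Lambda-\frac{\mathbb E[|T|Y^2]}{\Lambda^2}\ge\sqrt m\Big(\frac\beta\Lambda-\frac1{\Lambda^2}\Big)=\frac{\beta^2\sqrt m}4.\tag{13}$$

Together, (11), (12) and (13) give $2\sqrt\eta\ge\beta^2/8$. This is (6), and Theorem 2 follows. $\square$

## 5. Proof of Theorem 3

**Lower bound.** Apply Theorem 2 with $n=U$. We have $\lambda=\Theta(\log U)$ and $K_*\le U^{1-\gamma}(\log_2U)^d$, so $\log(n/K_*)=\Omega(\log U)$. The hard streams have at most $3U^{2d+1}\le U^C$ updates.

**Counting by factorization.** Round $U$ up to a power of two. The prefix-sum matrix factors as $Q=AB$, where $B$ records the dyadic intervals containing each point and $A$ decomposes each prefix into dyadic intervals. Both are 0/1 matrices. Each row of $A$ and each column of $B$ has at most $1+\log_2U$ ones.

The dominance matrix is $Q^{\otimes d}=A^{\otimes d}B^{\otimes d}$, and
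$$\|A^{\otimes d}\|_{2\to\infty}\|B^{\otimes d}\|_{1\to2}\le(1+\log_2U)^d.$$
Theorem 1(b) gives $O(\varepsilon^{-1}\log^{d+1/2}U)$ words, including seeds.

**Counting and quantiles by sampling.** We use the perfect $\ell_1$ sampler of Jayaram and Woodruff [19]. On polynomial-length streams with free randomness, it uses $O(\log^2D)$ bits and reports failure with probability at most $1/2$. Otherwise it returns an index whose law is within total variation distance $O(D^{-c})$ of $(|x_u|/\|x\|_1)_u$. The constant $c$ is arbitrary, so we can treat all the samples below as exact.

By Chebyshev's inequality, $O(\varepsilon^{-2})$ samples answer a counting query. The empirical quantile of $O(\varepsilon^{-2})$ samples likewise answers a quantile query. Both use $O(\varepsilon^{-2}\log U)$ words.

**Quantiles in $O(\varepsilon^{-1}\log^{3/2}U)$ words.** Now write $n=\|x\|_1$, which one counter maintains. For a query $q$, put
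$$\operatorname{dist}(u)=\max\{0,\ q-\operatorname{rank}(u),\ \operatorname{rank}(u-1)-q\}.$$
After rescaling $\varepsilon$, it suffices to find $u$ with $\operatorname{dist}(u)\le3\varepsilon n$.

Keep $O(1/\varepsilon)$ samplers, and call their outputs *candidates*. A sample has $\operatorname{dist}(u)\le\varepsilon n$ with probability at least $\varepsilon$. So with probability $0.9$, some candidate has this property.

The points with $\operatorname{dist}(u)\le\Delta$ form an interval. Apart from its two endpoints, this interval has mass at most $2\Delta$. Hence, for $i\ge0$, the expected number of distinct candidates with $\operatorname{dist}(u)\le6\cdot2^i\varepsilon n$ is $O(2^i)$.

Let $\delta$ be a small constant. For each $0\le i\le\log_2(1/\varepsilon)$, keep an independent rank sketch with error $2^i\varepsilon n$ and failure probability $\delta4^{-i}$. With median amplification, their total size is
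$$\sum_iO\big((i+1)2^{-i}\varepsilon^{-1}\log^{3/2}U\big)=O(\varepsilon^{-1}\log^{3/2}U).$$
Sketch $i$ estimates $\operatorname{dist}(u)$ to within $2^i\varepsilon n$, except with probability $2\delta4^{-i}$. Accept a candidate if, for every $i$, the estimate from sketch $i$ is at most $2^{i+1}\varepsilon n$. Output any accepted candidate.

A fixed candidate with $\operatorname{dist}(u)\le\varepsilon n$ is rejected with probability at most $3\delta$. A candidate with
$$3\cdot2^i\varepsilon n<\operatorname{dist}(u)\le6\cdot2^i\varepsilon n$$
is accepted with probability at most $2\delta4^{-i}$. These ranges cover all possible distances above $3\varepsilon n$. So the probability of accepting any such candidate is at most $\sum_iO(2^i)\,\delta4^{-i}=O(\delta)$. For small $\delta$, the query succeeds with probability at least $2/3$. $\square$
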